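\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[On the fundamental group of a toric arrangement]
{On the subgroups of the fundamental group of the complement of a toric arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\vvv}{\mathcal{V}}
\newcommand{\www}{\mathcal{W}}
\newcommand{\po}{\pi_1}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\conv}{conv}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\begin{abstract}
We show that every finitely presented group embeds in the fundamental group of the complement of a toric arrangement in $(\cc^*)^2$, and in that of a doubly periodic arrangement of rational lines in $\cc^2$. One arrangement serves for all groups at once. The main tool is a way of surrounding a line arrangement by periodic families of lines so that only a prescribed part of its braid monodromy produces relations.
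\end{abstract}

\maketitle

\section{Introduction}

A toric arrangement is a finite set of level hypersurfaces of characters in a complex torus. Its preimage under the exponential map is a periodic hyperplane arrangement. The complements of toric arrangements have much in common with those of finite hyperplane arrangements. Their rational cohomology rings are given by combinatorial data \cite{CDDMP}. They are formal \cite{Du}, so the same data determine the Malcev completion of the fundamental group. In the complexified case they have minimal cell structures, and presentations of their groups are known \cite{dD1,dD2}.

Rybnikov \cite{Ry} discovered that the group of a line arrangement holds more information than the combinatorics does; he detected the difference in a nilpotent quotient of class three. Much less is known about what lies beyond the nilpotent quotients. Groups of supersolvable toric arrangements are iterated semidirect products of free groups \cite{BD,BCD}, and groups of graphic arrangements are torsion-free and linear \cite{KS}. The questions whether arrangement groups are always torsion-free and residually finite are listed as open in \cite{KS}, and so is Zariski's question on the residual finiteness of the groups of plane curves. Failure of residual finiteness is known for other algebraic varieties \cite{To,HW}.

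We prove that the groups of toric arrangements have all the subgroups that a finitely presented group can have.

\begin{theorem}\label{main}
Let $G$ be a finitely presented group. There is a finite set of curves in $(\cc^*)^2$, each of the form
$$
z_2=\zeta\qquad\text{or}\qquad z_1=\zeta z_2^{\,q}\qquad(\zeta\text{ a root of unity},\ q\in\zz_{\geqslant0}),
$$
whose complement $M$ admits an embedding $G\to\po(M)$. The image lies in the fundamental group of the preimage of $M$ in $\cc^2$, which is the complement of a doubly periodic arrangement of rational lines.
\end{theorem}

By Higman's theorem \cite{Hi}, there is a finitely presented group containing all finitely generated recursively presented groups. This gives the following statement.

\begin{corollary}
There is a toric arrangement in $(\cc^*)^2$ whose group has as its finitely generated subgroups, up to isomorphism, exactly the finitely generated recursively presented groups.
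\end{corollary}

This group contains, for instance, all finite groups and all finitely presented simple groups. It is not residually finite, and its word problem is unsolvable. Since $M$ is the complement of a curve in $\cc P^2$, Zariski's question has a negative answer already for binomial curves. We have not been able to prove Theorem~\ref{main} for finite arrangements of straight lines. Remark~\ref{finite} indicates where periodicity is needed.

The proof has three parts. In Section~2 we attach a group $K$ to a finite set of points in the real plane with some marked directions. It is a quotient of the fiber group of the dual line arrangement, in which only the marked part of the braid monodromy is taken into account. In Section~3 we embed every such $K$ in the group of a toric arrangement. In Sections~4 and~5 we find a configuration for which $K$ contains a central extension of a given perfect group.

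The idea of prescribing a fundamental group by controlling the monodromy orbits of vanishing cycles is due to Bogomolov and Katzarkov \cite{BK}. They use base change ramified at the singular fibers, which takes one out of the class of toric arrangements. Our use of commuting copies of a group in a wreath product is in the tradition of \cite{NN}.

\section{The Group of a Marked Configuration}

Paths are composed from left to right, and meridians are oriented counterclockwise. We write ${}^gx=gxg^{-1}$ and $[x,y]=x^{-1}y^{-1}xy$.

Let $S\subset\qq^2$ be finite, and let $F_S=\po(\rr^2\setminus S)$. A \emph{segment} of $S$ is a set $\sigma=\conv(S\cap l)$, where the line $l$ contains at least two points of $S$. Take a thin disk around $\sigma$ and a base point next to it. We denote by $F_\sigma\subset F_S$ the group of this punctured disk, and by $z_\sigma$ its boundary loop. For a direction $v$, let $T_v$ be the product of the Dehn twists about the boundaries of these disks, over all segments of direction $v$. It fixes the loops that miss these disks. If the base point is next to such a segment $\sigma$, it acts on $F_\sigma$ as conjugation by $z_\sigma^{\pm1}$.

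\begin{definition}
A \emph{marked configuration} consists of $S$ and two disjoint sets $\vvv$, $\www$ of directions of its segments. Each direction in $\www$ is required to be that of exactly one pair of points of $S$; we call these the \emph{commuting pairs}. The \emph{group} $K$ of the configuration is the quotient of $F_S$ by the smallest normal subgroup which contains $[F_\sigma,F_\sigma]$ for the segments $\sigma$ of all commuting pairs and is invariant under $T_v^{\pm1}$ for all $v\in\vvv$.
\end{definition}

We shall derive relations in $K$ from three rules. The second is a form of the theorem of Oka and Sakamoto \cite{OSa}. If $P=S\cap\conv P$, we regard $F_P=\po(\rr^2\setminus P)$ as the group of a punctured neighborhood of $\conv P$.

\begin{lemma}\label{rules}
\textup{(a)} If $P=S\cap\conv P$ is in convex position and all its pairs are commuting, then the image of $F_P$ in $K$ is Abelian.

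\textup{(b)} Let $P,P'\subset S$ be separated by a line, and let $\conv(P\cup P')$ contain no other points of $S$. If all pairs in $P\times P'$ are commuting, then $F_P$ and $F_{P'}$, based on the separating line, commute in $K$.

\textup{(c)} Let $\sigma$ have direction $v\in\vvv$, and let $x$ be a loop, based next to $\sigma$, which misses the segments of direction $v$. If $x$ commutes in $K$ with $y\in F_\sigma$, then it commutes with $z_\sigma^kyz_\sigma^{-k}$ for all $k\in\zz$.
\end{lemma}

\begin{proof}
For (a), take the meridians along straight paths from an interior point. For (c), apply the powers of $T_v$.

For (b), order the points $p_1,p_2,\dots$ of $P$ by their distance from a generic separating line. Let $F_i$ be the group of the first $i$ of them, and assume that $F_{i-1}$ commutes with $F_{P'}$. The meridians of $P'$ along the segments from $p_i$ lie in the normal closure of $F_{P'}$ in $F_{i-1}*F_{P'}$, and they project to a basis of $F_{P'}$. Hence they generate the image of $F_{P'}$ in $K$. All of them commute with a meridian of $p_i$, which together with $F_{i-1}$ generates $F_i$.
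\end{proof}

To map $K$ to another group, one needs a homomorphism on $F_S$ with $T_v$-invariant kernel. The next proposition lets us exempt any points we wish from this requirement.

Let $(S,\vvv,\www)$ be a marked configuration in which each $v\in\vvv$ is the direction of just one segment $\sigma_v$. For each $v\in\vvv$, choose some points of $S\setminus\sigma_v$ and draw from each of them one of the two rays parallel to $v$. We call these rays and $\sigma_v$ the \emph{$v$-slits}. Let $\rho\colon F_S\to Q$ be a homomorphism, and move the base point next to $\sigma_v$. An element $g_v\in Q$ is \emph{adapted} to $v$ if it commutes with the images of all loops missing the $v$-slits, and $g_v^{-1}\rho(z_{\sigma_v})$ centralizes $\rho(F_{\sigma_v})$.

\begin{proposition}\label{slits}
Suppose that $\rho(F_\sigma)$ is Abelian for every commuting pair and that every $v\in\vvv$ has an adapted element. Let $\Delta\supset S$ be a disk. Then one can add points outside $\Delta$ so as to obtain a marked configuration $(S',\vvv,\www)$, with group $K$, such that
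\begin{enumerate}
\item for $v\in\vvv$, the segments of $S'$ of direction $v$ coincide inside $\Delta$ with the $v$-slits;
\item there is a homomorphism from $K$ to an overgroup of $Q$ which agrees with $\rho$ on $\po(\Delta\setminus S)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Replace $Q$ by its direct product with the free group on $\vvv$, and $g_v$ by $(g_v,v)$. We view $\rho$ as a flat principal bundle, and $g_v$ as an automorphism of it over the complement of the $v$-slits. At any point off all slits, the values of the $g_v$ freely generate a free group.

We shall extend the bundle to $\rr^2\setminus S'$, enlarging the structure group. We shall also extend each $g_v$ to the complement of the segments of direction $v$, in such a way that $g_v^{-1}z_\sigma$ centralizes $F_\sigma$ for each of these segments. (We omit $\rho$ from the notation.) Then $T_v$ changes the monodromy homomorphism by a conjugation, and (2) follows.

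Consider one of the rays, say from $t$ in the direction $v$. Surround a distant tail of it by a thin half-strip, disjoint from $\Delta$, from the other rays and from their half-strips. Inside the half-strip put two points $a,a'$ on the ray, in this order. For each $u\in\vvv\setminus\{v\}$, draw short segments $[a,e_u]$ and $[a',e'_u]$ of direction $u$, the first to the left of the ray and the second to the right. We add the points $a,a',e_u,e'_u$. If they are generic rational points subject to these conditions, no further segments with marked directions appear. Since the half-strip is unbounded, their meridians can be given arbitrary values without changing the bundle outside it.

Reach $a$ along the left side of the ray and $a'$ along the right side. Let the value of $a$ be a new free generator, and choose the value of $a'$ so that the loop around $[t,a']$ becomes $g_v$. Then $a'\in Qa^{-1}Q$. Therefore each of $a,a'$, together with the values of all the $g_u$ $(u\in\vvv)$ on its side of the ray, freely generates a free group.

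Now go through the segments $[a,e_u]$ in angular order, reaching the points $e_u$ from the left edge of the half-strip. Let $\hat a$ be the meridian of $a$ along the gap preceding $[a,e_u]$. By induction it is conjugate to $a$ by a word in the $g$'s, so $\hat a$ and the $g$'s form a basis of a free group. Up to the order of the factors, which is immaterial, the loop around $[a,e_u]$ is $z=\hat ae_u$. Consider the automorphism of this free group that conjugates $\langle\hat a,g_u\rangle$ by $\hat a^{-1}g_u$ and fixes the other $g$'s. Pass to the corresponding HNN extension, and let $e_u$ be its stable letter. Then $e_u$ commutes with $g_{u'}$ for all $u'\ne u$. The element $g_u^{-1}z$ commutes with $\hat a$ and $g_u$, hence with $e_u$. The meridian of $a$ along the next gap is $z^{-1}\hat az=g_u^{-1}\hat ag_u$, so the induction continues. Treat $a'$ in the same way.

Each $g_u$ now commutes with all new loops that miss the segments of direction $u$, and it has the required property near each of these segments. The half-strips are disjoint, so they can be treated independently.
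\end{proof}

\section{Construction of the Periodic Arrangement}

\begin{theorem}\label{embed}
The group $K$ of any marked configuration $(S,\vvv,\www)$ embeds in the group of a periodic line arrangement which covers a toric arrangement of the form described in Theorem~\textup{\ref{main}}.
\end{theorem}

We assume that some direction is marked, since otherwise $K$ is free. Given affine coordinates $(r,s)$ in $\qq^2$, a point $p$ determines the line
$$
L_p\colon\quad y=r(p)+s(p)w
$$
in $\cc^2$. Two such lines meet over $w=c(u)=-r(u)/s(u)$, where $u$ is the direction of the corresponding pair. We call $c(u)$ the \emph{level} of $u$. For $\operatorname{Im}w>0$, the map $(r,s)\mapsto r+sw$ identifies $\rr^2$ with the fiber over $w$ and takes each $p$ to $L_p$. Under this identification, the local groups of the multiple points over $c(u)$ are the groups $F_\sigma$ of the segments of direction $u$, and the monodromy about $c(u)$ is $T_u^{\pm1}$.

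We first choose coordinates in which exactly the marked levels are non-integral. Put the origin so that $S$ lies in an open half-plane bounded by a line through it, and no position vector of a point of $S$ has a marked direction. Let $U$ consist of one primitive integer vector for each direction of a segment or of a position vector. For the marked $u\in U$, choose distinct odd primes $\ell_u$ dividing none of the determinants of pairs from $U$, and let $\ell=\prod\ell_u$. By the Chinese remainder theorem there are integral linear forms $r,s$ such that $s>0$ on $S$, $s\ne0$ on $U$, and
$$
s\equiv\det(u,\cdot\,),\qquad r(u)\not\equiv0\pmod{\ell_u}\qquad\text{for all marked }u.
$$
Multiply $r$ by a suitable integer prime to $\ell$. Then $c(u)$ is an integer for unmarked $u\in U$, while for marked $u$ its denominator is a positive power of $\ell_u$.

Let $m>0$ be divisible by the denominators of $c(v)$ for $v\in\vvv$ and congruent to $1$ modulo $\ell_u$ for $u\in\www$. Dividing $r$ and $s$ by the same integer, we make all the numbers $q_p=1/s(p)$, $p\in S$, into integers divisible by $\ell$ and greater than $m+1$. Then
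$$
P=\prod_{p\in S}(q_p-1)(q_p-m-1)
$$
is prime to $\ell$. Finally, multiply $r$ by a large multiple $\Lambda$ of $P$ prime to $\ell$. This dilates the arrangement $\{L_p\}$ by the factor $\Lambda$. Now $L_p$ has an equation $w-q_py=\nu_p$ with $\nu_p\in P\zz$.

We introduce three families of \emph{background lines}:
$$
y\in\zz,\qquad w-(m+1)y\in P\zz,\qquad w-y\in P\zz.
$$
The lines of the first family are called \emph{horizontals}, and those of the third are called \emph{rods}. Rods have slope $1$. All other background lines, and all $L_p$, have slopes in $[0,\frac12]$. Put $C=\zz\cup\frac Pm\zz$. The following properties are read off from the equations.

\begin{itemize}
\item[(P1)] Background lines meet each other only over $C$, and they meet the lines $L_p$ only over $\zz$.
\item[(P2)] Over each point of $\zz$, every rod meets a horizontal. Over each point of $C\setminus\zz$, every rod meets a line of the second family, and the horizontals meet nothing.
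\item[(P3)] The level of a segment of $S$ lies in $C\setminus\zz$ if its direction is in $\vvv$, outside $C$ if its direction is in $\www$, and in $\zz$ otherwise.
\end{itemize}

Call a rod \emph{free} at $c\in\zz$ if it meets no $L_p$ over $c$. The distance between rods does not depend on $\Lambda$. Hence, for large $\Lambda$, distinct levels of segments are separated by integers, and we also have the following.

\begin{itemize}
\item[(P4)] Let $\{p,p'\}$ be a commuting pair and $c\in\zz$. Either a free rod passes between $L_p$ and $L_{p'}$ over $c$, or both of the following hold: no other level of a segment lies between $c$ (inclusive) and the level of the pair, and over $c$ every other $L_{p''}$ is separated from $L_p$ and $L_{p'}$ by a free rod.
\end{itemize}

Our periodic arrangement consists of the vertical lines $w\in C$, the background lines, and the lines $w-q_py\in\nu_p+N\zz$, where $N$ is a large multiple of $P$. Let $M'$ be its complement. The map $(w,y)\mapsto(e^{2\pi iw/N},e^{2\pi iy/N})$ makes $M'$ a covering of a complement $M$ of the required form.

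Regard a neighborhood of $\conv S$ as part of a fiber over the upper half-plane. It lies in the strip $Z=\{0<s<1/(m+1)\}$, which contains no background punctures. For large $N$, the punctures coming from nontrivial translates of the $L_p$ lie off all lines of marked directions that meet $\conv S$. We thus have a homomorphism $F_S\to\po(M')$. By (P3) a commuting pair gives a double point of the arrangement, so its commutator is killed. By (P1) and (P2), the monodromy about $c(v)$, $v\in\vvv$, acts on $F_S$ as $T_v^{\pm1}$, so the kernel is invariant under $T_v^{\pm1}$. We obtain a homomorphism $K\to\po(M')$, and it remains to prove that it is injective.

Let $X$ be the complement of the vertical and background lines. By (P1) it is a fiber bundle over $B=\cc\setminus C$, and the $L_p$ are sections. Its universal covering $\tilde X$ is a bundle of planes over the universal covering $\tilde B$. Fix a lift $\tilde Z$ of the strip $Z$ in one fiber. Let $\tilde L_p$ be the lift of $L_p$ meeting $\tilde Z$, and put
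$$
Y=\tilde X\setminus\bigcup_{p\in S}\tilde L_p .
$$
We call the points of the $\tilde L_p$ in a fiber the \emph{chosen points}. The fiber of $Y$ containing $\tilde Z$ has fundamental group $F_S$. A null-homotopy in $M'$ of a loop from $F_S$ lifts to $Y$. It therefore suffices to show that the kernel of $F_S\to\po(Y)$ dies in $K$.

The base $B$ is homotopy equivalent to a graph whose vertices are the intervals of $\rr\setminus C$. For each $c\in C$ it has two edges, the upper and the lower halves of a small circle about $c$; we call them \emph{steps}. Thus $\tilde B$ corresponds to a tree, which we root at an interval adjacent to the initial half-plane. By (P3), two chosen points can collide only if they form a commuting pair, and this happens over vertices of the tree. Elsewhere $Y$ is a locally trivial bundle. By the van Kampen theorem, $\po(Y)$ is the quotient of $F_S$ by the local commutators of all collisions, transported to the root along reduced paths in the tree. Collisions met on the way are bypassed from above.

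Call a step \emph{bad} if it is a lower step about an integer. A path without bad steps is a product of paths in the upper half-plane and loops about points of $C\setminus\zz$. By (P2) and (P3), the monodromy of such a loop preserves $Z$ and acts on $F_S$ trivially or as some $T_v^{\pm1}$ with $v\in\vvv$. So along such a path the chosen points stay in a single lift of $Z$, and any collision at its end gives a relation valid in $K$. Over real $w$, the strip $Z$ becomes a band around the graph of a function on the real $y$-axis. It contains the points of the $L_p$, passes above the horizontals, and passes below the other background punctures.

The next lemma says that the effect of a bad step cannot be undone.

\begin{lemma}\label{wall}
Let the first bad step of a reduced path from the root be taken about $c$, and let $b$ be a rod free at $c$. From this step on, the fiber of $\tilde X$ contains a properly embedded line, a \emph{wall}, which separates the chosen points with $L_p(c)<b(c)$ from those with $L_p(c)>b(c)$. Along the path it changes only by isotopy in the complement of the chosen points. At first it crosses $\tilde Z$ once, and the walls of different rods are always disjoint.
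\end{lemma}

\begin{proof}
In this proof ``vertical'' refers to the imaginary direction in a fiber. During a step about $c'\in C$ we have $w=c'+\epsilon e^{i\theta}$, and the puncture $b$ makes a half-turn of radius $\epsilon$ about $b(c')$. All other lines through this multiple point stay inside the concentric disk $D$ of radius $\frac34\epsilon$. By (P2), $D$ contains a background puncture. All remaining points have real parts far from $b(c')$.

Just before the bad step, join $\tilde Z$ to the puncture $b$ by a short vertical segment. This singles out an end $\beta$ of the fiber of $\tilde X$ lying over $b$. Divide the fiber by the cyclic stabilizer of $\beta$ and fill in the puncture by a point $\hat b$. We get a plane $\hat F$, which we carry along the path together with the images of the chosen points.

During any step, the lift of $\partial D$ adjacent to $\hat b$ is a properly embedded line in $\hat F$, because $D$ contains a puncture. Draw the two vertical rays from $D$, upward and downward. Their lifts attached to this line alternate. When $w$ is real, they cut the side containing $\hat b$ into a doubly infinite sequence of \emph{sectors}. The step takes $\hat b$ across one ray into the next sector, and no point crosses the rays of the other kind. We claim that after each step, starting with the bad one,

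\smallskip
$(*)$ \emph{no chosen point lies in the sector of $\hat b$, or in any later sector in the direction of its rotation.}
\smallskip

Left and right play symmetric roles, so in each case we may assume that the step under discussion, or the one just made, moves $b$ from left to right.

\emph{The bad step.} Let $l$ be a vertical line just to the left of the initial position of $b$, and $\hat l$ its lift adjacent to $\hat b$. The band $Z$ passes below $b$ and then above the horizontal in $D$. Hence the chosen points to the left of $b$ lie to the left of $\hat l$. Those to the right of $b$ lie beyond the adjacent lift of the upward ray, or on the other side of the lifted $\partial D$. During a lower step nothing crosses $l$, the upward ray or $\partial D$. This gives $(*)$.

\emph{A step about the same point as the preceding step.} Since the path is reduced, this step uses the other half-plane and continues the rotation. Nothing crosses the ray that $\hat b$ crossed last, so $(*)$ persists.

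\emph{A step about the next point of $C$.} Consider the lift through $\hat b$ of the vertical line through $b$. Its right side lies in the sector of $\hat b$, so by $(*)$

\smallskip
$(**)$ \emph{no chosen point lies on the forward side of this line.}
\smallskip

This remains true while $w$ runs along the interval. Define $l$ and $\hat l$ for the new step as above. All chosen points lie to the left of $\hat l$, and they stay there during the step. The left side of $\hat l$ is contained in the sector that $\hat b$ leaves. This proves $(*)$, and hence also $(**)$, after every step.

We now define the wall. During a lower step nothing crosses the downward vertical ray from $b$, and during an upper step nothing crosses the upward one. The wall will be a lift of this ray, ending at $\beta$. For the bad step take the lift crossing $\tilde Z$; it separates the chosen points as required. When the next step uses the other half-plane, replace the wall by the adjacent lift of the opposite ray on the forward side. The region between these two lifts maps homeomorphically onto the forward side in $(**)$, so it contains no chosen points. Thus the isotopy class of the wall does not change. Vertical rays from different rods are disjoint, because the rods are parallel.
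\end{proof}

\begin{proof}[Proof of Theorem~\ref{embed}]
Consider a collision of $\tilde L_p$ and $\tilde L_{p'}$ reached by a reduced path whose first bad step is about $c$. By Lemma~\ref{wall}, no free rod separates $L_p$ from $L_{p'}$ over $c$. So the second alternative of (P4) holds. At most two walls then cut out a simply connected region containing these two chosen points and no others, and this region persists until the collision. Transport the local commutator back to the moment before the bad step. It lands in the commutator subgroup of the group of the piece of $\tilde Z$ between the walls. No other level of a segment lies between $c$ and that of $\{p,p'\}$, so this group is conjugate to $F_{[p,p']}$. The rest of the way to the root applies a product of twists $T_v^{\pm1}$, $v\in\vvv$. Hence the relation holds in $K$.
\end{proof}

\begin{remark}\label{finite}
The proof of Lemma~\ref{wall} needs every rod to meet another line over every point of $C$. This property is lost when the periodic families are cut down to finite ones.
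\end{remark}

\section{Computations for a Chain Configuration}

Let $G$ be a finitely presented group. We build a configuration consisting of a central set $D$ of \emph{pivots} and a chain of $201$ small \emph{blocks}. Each block will carry a copy of the generators of $G$. The relators of $G$, and the words identifying consecutive copies, will be forced to commute with certain distant blocks.

Choose a finite presentation of $G$ whose generators come in pairs $t,\bar t$, and whose relators are the words $t\bar t$ and some further positive words of length at least two. Take the graph of a concave piecewise linear function with slopes in $(-1,1)$, having a separate edge for each relator, these edges being pairwise disjoint. On each of them place one point for each letter of its relator. Call this finite set the \emph{pattern}. Its \emph{defining segments} are of two kinds: those on the edges, and those joining each letter of a further relator to the inverse letter in the corresponding $t\bar t$. In terms of meridians approached from below, the loop around an edge is its relator, if the letters are placed in the appropriate order. The loop around a segment of the second kind is the product of its two meridians. So the free group of the pattern, modulo the loops around the defining segments, is $G$. We choose the pattern so that no two of its segments are parallel.

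The set $D$ contains points $a_n,b_n$, indexed by $n$ modulo $8$, with approximately the following heights.
$$
\begin{array}{c|rrrrrrrr}
n&0&1&2&3&4&5&6&7\\\hline
a_n&2&-2&20&-3&3&-20&4&-4\\
b_n&10&11&-12&-13&14&15&16&17
\end{array}
$$
Note that $b_n$ is never between $a_{n-1}$ and $a_n$. For each defining segment of slope $\lambda$, the set $D$ will also contain a point of height close to $-\lambda$. All pivots lie close to the parabola $x=\tau y^2$, in convex position, where $\tau>0$ is small.

Let $\Omega=\{x^2+\tau y^2<1\}$. Put $u_0=(1,0)$, and for $0\leqslant n<200$ let $u_{n+1}$ be the second point of $\partial\Omega$ on the line $u_na_n$. As $\tau\to0$, the pivots approach the axis $x=0$, and
\begin{equation}\label{limit}
u_n\to\bigl((-1)^n,\,(-1)^{n+1}y_n\bigr),\qquad y_0=0,\quad y_{n+1}\geqslant y_n+4 .
\end{equation}
The assertions below about mutual positions are checked in this limit and hold for small $\tau$. Fix $\tau$ and small disjoint disks $B_n$ about the $u_n$. The points of block $n$ will lie outside $\bar\Omega$, at a distance from $u_n$ much smaller than the radius of $B_n$.

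We choose all points one at a time. Each is rational and generic, except that it may be required to lie on one line through two earlier points. In this way only the prescribed collinearities occur, and no two segments are parallel.

\smallskip
\emph{The cores of the blocks.} The core $P_0(0)=\{q_{i,0}\}$ is a small homothetic copy of the pattern near $u_0$. On the line of each defining segment we put its pivot. We denote by $q_{i,0}$ also the meridian along the straight path from $a_0$. These paths reach the pattern from above. By concavity, so does the path along the line of an edge. Hence the loop around an edge, approached from its pivot, is a product of the corresponding $q_{i,0}$ with positive exponents.

For $n\geqslant1$ the core $P_0(n)$ consists of points $p_{i,n}$ and $q_{i,n}$. The point $p_{i,n}$ lies on the line $q_{i,n-1}a_{n-1}$, and all the $p_{i,n}$ lie very close to one vertical line. The point $q_{i,n}$ lies on the line $p_{i,n}b_n$, extremely close to $p_{i,n}$. Since $b_n$ is not between $a_{n-1}$ and $a_n$, the straight paths from $a_{n-1}$ and from $a_n$ give the same basis of meridians in $B_n$. We denote these meridians again by $p_{i,n},q_{i,n}$. The loop around $[p_{i,n},q_{i,n}]$, approached from $b_n$, is their product. Its order depends on the side of $p_{i,n}$ on which $q_{i,n}$ is placed, and we choose the side for which it is $q_{i,n}p_{i,n}$.

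The lines through pivots used so far are called \emph{word lines}.

\smallskip
\emph{The remaining points.} Call a pivot \emph{available} to block $n$ if it is different from $a_{n-1},a_n,b_n$ and, when $n=0$, from the pivots of the defining segments. Let $k=|D|$. For $0\leqslant j<k$ we obtain $P_{j+1}(n)$ from $P_j(n)$ by adding one point on each line that passes through an available pivot and contains exactly one point of $P_j(n)$. These are the \emph{shift lines}. Each new point is placed outside a dilate of $\Omega$ containing all earlier points of the block. Block $n$ is the set $P_k(n)$, and $S$ is the union of $D$ and all blocks.

Thus $P_j(n)$ is the part of the block lying in some dilate of $\Omega$. Let $F_j(n)$ be its free group, based in the convex set $B_n\cap\Omega$, which contains no points of $S$. We have $F_0(n)\subset\dots\subset F_k(n)$.

\smallskip
\emph{The marking.} Call blocks $m$ and $n$ \emph{partners} if
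$$
|m-n|\in\{50,51,100,101\}.
$$
Then $m-n\not\equiv0,\pm1\pmod 8$, so every pivot is available to at least one of two partners. The commuting pairs are all pairs of pivots and all pairs of points taken from two partners. The set $\vvv$ consists of the directions of the word lines and the shift lines.

\smallskip
\emph{The slits.} Rays from points of blocks are always drawn in the direction of increasing $|x|$. They miss $\Omega$ and the other disks $B_n$.

For a word line with pivot $d$, choose a pivot $c$ adjacent to $d$ in height, its \emph{companion}. If $d=a_n$, we take $c$ below $d$ for even $n$ and above $d$ for odd $n$. Draw rays from all points off this line except $c$. None of them crosses $[c,d]$.

Fix a cyclic order on $D$, and write $e^+$ for the successor of $e$. For a shift line through a pivot $e$ and block $n$, draw rays from all points of blocks which lie neither on the line nor in a partner of $n$. Draw also a ray from $e^+$, pointing away from $B_n$. This last ray misses the chord $[u_n,u_m]$ for every partner $m$. That is clear if $m-n$ is even. If $m-n$ is odd, the chord meets $x=0$ at a height of absolute value at least $100$, by \eqref{limit}, whereas the ray stays within vertical distance $40$ of the line $u_ne$.

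\smallskip
\emph{The base paths.} Take the base point in $B_0\cap\Omega$. Let $\eta_n$ be the path to $B_n\cap\Omega$ along the chords $u_0u_1,\dots,u_{n-1}u_n$. On the chord $u_ju_{j+1}$ it passes just above $a_j$ for even $j$ and just below $a_j$ for odd $j$. We use $\eta_n$ to regard $F_j(n)$ as a subgroup of $F_S$. Then
$$
F_S=\po(\Omega\setminus D)*F_k(0)*\dots*F_k(200).
$$
For partners $m,n$, let $H(m,n)\in\zz^D$ be the vector of winding numbers of the loop $\eta_m[u_m,u_n]\eta_n^{-1}$.

For $0\leqslant n<200$, the \emph{words of link $n$} are
\begin{equation}\label{words}
q_{i,n}\,p_{i,n+1}\qquad\text{and}\qquad q_{i,n+1}\,p_{i,n+1}.
\end{equation}
For $n=0$ we include also the loops around the defining segments, approached from their pivots. There is one word for each word line. Let $\sigma$ be the segment of $S$ on that line and $d$ its pivot, and take the base point next to $d$ on the side of the companion. Then
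\begin{equation}\label{boundary}
z_\sigma=wd,
\end{equation}
where $w$ is the word of the line, transported by a path in $\Omega\setminus D$. This is evident when $d$ is an end of $\sigma$. Suppose that $d=a_n$ with $n$ even. From below, $z_\sigma=qdp=q(dpd^{-1})d$, where $q$ and $p$ are the meridians of the right and left ends. Conjugation by $d$ moves the path to $p$ over $a_n$, as in the definition of $\eta_{n+1}$. The case of odd $n$ differs by a half-turn of the picture.

We say that block $m$ \emph{tests} link $n$ if $m-n\in\{51,101,-50,-100\}$. It is then a partner of both $n$ and $n+1$.

\begin{lemma}\label{winding}
\textup{(a)} For partners $m,n$, no coordinate of $H(m,n)$ is zero.

\textup{(b)} If $m$ tests link $n$, then $H(m,n)$ and $H(m,n+1)$ have the same coordinates at $a_n$ and at its companion.
\end{lemma}

\begin{proof}
(a) Count crossings with the upward ray from a pivot $d$. An even chord $j$ contributes $1$ if $a_j$ is not lower than $d$. An odd chord contributes $-1$ if $a_j$ is strictly higher than $d$. Since $a_2$ is the highest pivot and $a_5$ the lowest, any eight consecutive chords contribute at least $1$. Between partners there are at least six such periods. The remaining chords contribute at least $-4$, and the closing chord at least $-1$. So the total is positive.

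(b) By \eqref{limit}, $u_m$ lies above the line $u_nu_{n+1}$ for even $n$ and below it for odd $n$. The two vectors differ by the class of the triangle $u_mu_nu_{n+1}$, indented at $a_n$ toward $u_m$. This loop encloses neither $a_n$ nor its companion.
\end{proof}

Let $Q=G^{\zz^D}\rtimes\Sym(\zz^D)$, and identify $G$ with the factor at $0\in\zz^D$. We define $\rho\colon F_S\to Q$. A loop in $\Omega\setminus D$ goes to the translation of $\zz^D$ by its vector of winding numbers. On $F_0(0)$ we take the map onto $G$ given by the pattern. Put
$$
\rho(q_{i,n})=\rho(q_{i,0}),\qquad \rho(p_{i,n})=\rho(q_{i,0})^{-1}.
$$
The meridian of each further point of a block, taken along its shift line, is a new free generator. We give it the value in $G$ that makes the loop around the two block points of that line trivial. Thus $\rho(F_k(n))=G$ for all $n$, and $\rho$ kills all words.

\begin{lemma}\label{model}
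The homomorphism $\rho$ satisfies the hypotheses of Proposition~\textup{\ref{slits}}.
\end{lemma}

\begin{proof}
Translations commute with each other. Seen from block $n$ along the chord, a partner $m$ is mapped to the factor at $H(n,m)\ne0$, which commutes with $G$. So the groups of all commuting pairs have Abelian images.

For a word line with pivot $d$, the element $\rho(d)$ is adapted. Indeed, it equals $\rho(z_\sigma)$ by \eqref{boundary}, and the loops missing the slits are generated by $z_\sigma$ and a meridian of the companion.

Consider a shift line through $e$ and block $n$, with the base point in $B_n\cap\Omega$. Here $\rho(z_\sigma)=\rho(e)$. Let $g$ be the permutation of $\zz^D$ that translates by $e$ on the hyperplane where the $e^+$-coordinate vanishes, and fixes all other points. Then $g^{-1}\rho(e)$ fixes this hyperplane pointwise and commutes with $\rho(e)$, so it centralizes $\rho(F_\sigma)$. The loops missing the slits are generated by $z_\sigma$, by meridians in $\Omega$ of the pivots other than $e$ and $e^+$, and by the groups of the partners. A partner $m$ is reached along its chord, if necessary after going around $e$. The permutation $g$ commutes with the translations along all pivots except $e^+$. The image of block $m$ lies in a factor whose $e^+$-coordinate is that of $H(n,m)$. This coordinate is nonzero by Lemma~\ref{winding}(a), so $g$ centralizes that factor. Hence $g$ is adapted.
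\end{proof}

Let $K$ be the group given by Proposition~\ref{slits}, for a disk $\Delta$ containing $\Omega$ and all $B_n$. From now on we compute in $K$. By Lemma~\ref{rules}(a), the map $\po(\Omega\setminus D)\to K$ factors through $\zz^D$. So we can conjugate by elements of $\zz^D$.

\begin{lemma}\label{shift}
Let $m,n$ be partners, and let $h\in\zz^D$ agree with $H(m,n)$ in at least one coordinate. Then $F_0(m)$ commutes with ${}^hF_0(n)$.
\end{lemma}

\begin{proof}
In this proof we connect the two blocks by their chord, instead of by $\eta_m$ and $\eta_n$. We must then show that $F_0(m)$ commutes with ${}^hF_0(n)$ whenever some coordinate of $h$ vanishes, say the one at $d_0$. Let $d_0,d_1,\dots,d_{k-1}$ be the pivots in cyclic order. We prove by induction on $i$, $0\leqslant i<k$, that
$$
F_{k-i}(m)\text{ commutes with }{}^hF_{k-i}(n)\quad\text{for all }h\in\langle d_1,\dots,d_i\rangle .
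$$
For $i=0$ this is Lemma~\ref{rules}(b).

Let $i\geqslant1$, $e=d_i$ and $j=k-i$. The assertion is symmetric in $m$ and $n$, so we may assume that $e$ is available to $n$. Let $x\in{}^hF_{j+1}(m)$ with $h\in\langle d_1,\dots,d_{i-1}\rangle$. Each point of $P_j(n)$ lies on a shift line through $e$, and both block points of this line belong to $P_{j+1}(n)$. Let $\sigma$ be its segment, and let $J\subset F_{j+1}(n)$ be the group of these two points. By induction $x$ commutes with $J$.

Take the base point in $B_n\cap\Omega$, on the side of $\sigma$ facing $u_m$. The element $h$ involves neither $e$ nor $e^+$, and the chord to block $m$ misses the slits. Hence $x$ is represented by a loop missing the slits. By Lemma~\ref{rules}(c), $x$ commutes with the normal closure of $J$ in $\langle J,z_\sigma\rangle=\langle J,e\rangle$. In particular it commutes with ${}^{e^t}J$ for all $t$. The straight meridians from $e$ to the points of $P_j(n)$ generate $F_j(n)$, and each lies in one of the groups $J$. This completes the induction.
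\end{proof}

\begin{proposition}\label{test}
If block $m$ tests link $n$, then $F_0(m)$ commutes in $K$ with all words of link $n$.
\end{proposition}

\begin{proof}
Let $w$ be such a word, $d$ its pivot and $c$ the companion. The meridian $c$ commutes with $d$ and misses the slits. By Lemma~\ref{rules}(c) and \eqref{boundary}, it commutes with the normal closure of $d$ in $\langle w,d\rangle$. Hence it commutes with $w\cdot{}^{d^\beta}w^{-1}$ for every $\beta$. Therefore, for all integers $\alpha,\beta$,
$$
w={}^{c^\alpha}w\cdot{}^{c^\alpha d^\beta}w^{-1}\cdot{}^{d^\beta}w .
$$
Let $\alpha$ and $\beta$ be the coordinates at $c$ and $d$ of $H(m,n')$, where $n'$ is a block containing letters of $w$. If there are two such blocks, they give the same values by Lemma~\ref{winding}(b). By Lemma~\ref{shift}, each of the three factors on the right commutes with $F_0(m)$.
\end{proof}

\section{Toric Arrangements Whose Groups Contain a Given Group}

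Let $E\subset K$ be generated by $F_0(0),\dots,F_0(200)$. Let $R\subset E$ be the subgroup generated by the words of all links.

\begin{lemma}\label{normal}
The subgroup $R$ is normal in $E$, and $E/R\cong G$.
\end{lemma}

\begin{proof}
By \eqref{words}, $q_{i,n}\in Rq_{i,n+1}$. Hence $E$ is generated by $R$ and the $q_{i,0}$. Let $w$ be a word of some link, and let $m$ test this link. Writing $q_{i,0}=rq_{i,m}$ with $r\in R$, we get from Proposition~\ref{test}
$$
q_{i,0}\,w\,q_{i,0}^{-1}=rwr^{-1}\in R.
$$
So conjugation by each $q_{i,0}$ maps $R$ into itself. Each $q_{i,0}$ occurs in the word of an edge of the pattern. This word is an element $x_1\cdots x_l$ of $R$ whose factors are among the $q_{i',0}$. In the chain
$$
R={}^{x_1\cdots x_l}R\subseteq{}^{x_1\cdots x_{l-1}}R\subseteq\dots\subseteq{}^{x_1}R\subseteq R
$$
all inclusions must be equalities. Thus every $q_{i,0}$ normalizes $R$.

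The group $E/R$ is generated by the $q_{i,0}$, and the loops around the defining segments are trivial in it. So it is a quotient of $G$. By Lemma~\ref{model} and Proposition~\ref{slits}, $\rho$ induces a homomorphism $E/R\to G$, which is inverse to the quotient map.
\end{proof}

\begin{lemma}\label{central}
For all $i,j$, the element $[q_{i,n},q_{j,n+50}]$ does not depend on $n$, $0\leqslant n\leqslant150$, and it centralizes $R$.
\end{lemma}

\begin{proof}
A commutator $[x,y]$ does not change if one entry is multiplied on the left by an element commuting with the other. Block $n$ tests link $n+50$, and block $n+51$ tests link $n$. Hence
$$
[q_{i,n},q_{j,n+50}]=[q_{i,n},q_{j,n+51}]=[q_{i,n+1},q_{j,n+51}].
$$
Now consider link $l$. If $l<100$, write the commutator in blocks $l+51$ and $l+101$. If $l\geqslant100$, write it in blocks $l-100$ and $l-50$. In either case both blocks test link $l$, so the commutator commutes with its words.
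\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Baumslag, Dyer and Miller \cite{BDM} proved that every finitely presented group embeds in a finitely presented acyclic group. We may therefore assume that $H_1(G,\zz)=H_2(G,\zz)=0$.

Let $\tilde G$ be the centralizer of $R$ in $E$. By Lemma~\ref{normal}, its image in $E/R\cong G$ is normal. By Lemma~\ref{central}, this image contains the commutators of all pairs of generators. Since $G$ is perfect, $\tilde G\to G$ is surjective. Its kernel $\tilde G\cap R$ is central in $\tilde G$. Every central extension of $G$ splits, because $H_1$ and $H_2$ vanish. Thus $G$ embeds in $\tilde G\subset K$, and Theorem~\ref{embed} finishes the proof.
\end{proof}

\begin{remark}
The acyclic subgroup just constructed is perfect, so it dies in every solvable quotient of $\po(M)$. Neither the Malcev completion nor the nilpotent quotients used in \cite{Ry} retain any of its elements.
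\end{remark}

\end{document}
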